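\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\spa}{\par\medskip\noindent\refstepcounter{equation}\textbf{(\theequation)}\ }

\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathscr X}\newcommand{\cZ}{\mathscr Z}\newcommand{\cG}{\mathscr G}
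\newcommand{\bL}{\mathbf L}\newcommand{\bU}{\mathbf U}\newcommand{\fa}{\mathfrak a}
\newcommand{\MB}{M_{\mathrm B}}\newcommand{\MD}{M_{\mathrm{Dol}}}
\newcommand{\IC}{\mathcal{IC}}\newcommand{\ee}{\mathrm e}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}

\title{A fibrewise form of the geometric P=W conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a refinement of the geometric P=W conjecture which accounts for every fibre of the Hitchin map, for $\GL_r$ and $\SL_r$, in any positive genus and any degree. To each spectral curve, possibly reducible or non-reduced, we attach an explicit affine variety. We show that it models the character variety at infinity along the corresponding Hitchin fibres, and that it is homotopy equivalent to them. Under this equivalence its weight filtration is the perverse filtration of the fibre, in all weights.
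\end{abstract}
\maketitle

\section{Introduction}
The character variety of a compact Riemann surface is affine, but as a topological space it is fibred in projective varieties, the fibres of the Hitchin map. The geometric P=W conjecture predicts that this fibration is reflected in the algebraic geometry of the character variety at infinity.

We show that each single fibre can be recovered there, up to homotopy, together with the perverse filtration on its cohomology.

\subsection{The P=W conjectures}
Let $C$ be a compact Riemann surface of genus $g\ge1$, let $G$ be $\GL_r$ or $\SL_r$, and let $d$ be an integer. Write $\MD$ for the moduli space of semistable $G$-Higgs bundles of degree $d$, and $\MB$ for the corresponding character variety, which is the untwisted one if $d=0$. Both have dimension $2n$, and they may be singular. Non-abelian Hodge theory gives a homeomorphism $\Psi\colon\MD\to\MB$. Let $\chi\colon\MD\to\Lambda$ be the Hitchin map.

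The \emph{geometric P=W conjecture} of Katzarkov, Noll, Pandit and Simpson \cite{KNPS15} says that near infinity $\Psi$ identifies, up to homotopy, the projection of $\MD$ onto the sphere of the Hitchin base with the projection of $\MB$ onto its dual boundary complex. Mauri, Mazzon and Stevenson formulated it for singular character varieties and proved it in rank one and in genus one \cite[Theorem B]{MMS22}. Huang and Su have since proved it in every genus \cite{HS26a,HS26b}.

The \emph{cohomological P=W conjecture} \cite{dCHM12} says that $\Psi$ matches the perverse filtration of $\chi$ with the weight filtration of $\MB$. By \cite[Theorem A]{MMS22}, and under a technical assumption, the geometric conjecture implies its highest weight part.

Both results of \cite{MMS22} rest on matching a \emph{general} Hitchin fibre with a real torus near the boundary of $\MB$. As explained in \cite[\S6.2]{MMS22}, the geometric conjecture does not see the other fibres, and it has to be refined before it can explain the lower weights. We state and prove such a refinement.

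\subsection{The geometric P=W conjecture for every fibre}
For $a\in\Lambda$ put $\MD(a)=\chi^{-1}(a)$. In Definition \ref{def:stokes} we attach to the spectral curve of $a$ an affine variety $\MB(a)$. It parametrises local systems on the punctured spectral curve, with a cyclic configuration of flags at each branch point. For general $a$ it is a torus $(\C^*)^{2n}$, and for $a=0$ it is $\MB$ itself.

Embed $\MB(a)$ in an affine space, and let $\MB(a)_{<R}$ be its intersection with the open ball of radius $R$. We write $ta$ for the action of $t\in\C^*$ on $\Lambda$. Scaling the Higgs field identifies $\MD(ta)$ with $\MD(a)$.

\begin{mainthm}[\S\ref{sec:proofA}]\label{thmA}
Let $a\in\Lambda$ be arbitrary. There exist $\delta_0>0$ and, for all $t\gg0$, holomorphic open embeddings
$\iota_t\colon\MB(a)_{<\ee^{\delta_0t}}\hookrightarrow\MB$
with the following properties.
\begin{enumerate}
\item For every neighbourhood $U$ of $a$ there is $\delta>0$ such that
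\[\iota_t\big(\MB(a)_{<\ee^{\delta t}}\big)\subseteq\Psi\big(\chi^{-1}(tU)\big)\qquad\text{for }t\gg0.\]
\item For every $\delta\in(0,\delta_0]$ there is a neighbourhood $U$ of $a$ such that the opposite inclusion holds for $t\gg0$.
\end{enumerate}
These inclusions induce a homotopy equivalence $\MD(a)\simeq\MB(a)$ and an isomorphism
\[\Psi_a^*\colon IH^*(\MB(a))\xrightarrow{\ \sim\ }H^*(\MD(a),\IC_{\MD}).\]
\end{mainthm}

The closest earlier result is \cite[Theorem 1.3]{HS26b}. It gives torus charts of this kind for smooth spectral curves close to a cyclic cover of $C$; see also \cite[Proposition 11.1]{HS26a}. Theorem \ref{thmA} places no condition on the spectral curve, and the fibre may meet the singular locus of $\MD$.

\subsection{From the geometric to the cohomological conjecture}
The target of $\Psi_a^*$ is the stalk of $R\chi_*\IC_{\MD}$ at $a$, so it carries a perverse filtration $P$; see \eqref{par:perverse}. The refined geometric statement determines this filtration completely.

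\begin{mainthm}[\S\ref{sec:proofB}]\label{thmB}
For every $a\in\Lambda$ and every $k$,
\[P_kH^*(\MD(a),\IC_{\MD})=\Psi_a^*W_{2k}IH^*(\MB(a))=\Psi_a^*W_{2k+1}IH^*(\MB(a)).\]
\end{mainthm}

The single case $a=0$ is the cohomological P=W conjecture, and we do not claim that statement as new. It was proved for $\GL_r$ in coprime degree in \cite{MS24,HMMS,MSY25}. For other groups and for singular spaces see \cite{Su26} and the work of Fu cited in \cite[\S1.8]{HS26b}. Our proof uses none of these results.

\begin{maincor}[\S\ref{sec:proofB}]\label{corC}
Suppose that $\MD$ is smooth along $\MD(a)$, for instance because $\gcd(r,d)=1$ or because the spectral curve is integral. Then $P_k\cup P_l\subseteq P_{k+l}$ in $H^*(\MD(a),\Q)$, and the ring $H^*(\MD(a),\C)$ has a multiplicative grading which splits $P$.
\end{maincor}

We do not treat other reductive groups or punctured curves.

\subsection{Non-Archimedean approach}
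As the Higgs field tends to infinity in the direction $a$, the harmonic metrics converge to a family of norms on a local system over a non-Archimedean field. We triangulate $C$ so that every such family is diagonal on each face. The transition matrices then satisfy finitely many inequalities, and a maximum principle shows that these inequalities characterise $a$. They define a degeneration of a part of $\MB$ to $\MB(a)$. A trace computation shows that this degeneration is locally trivial even at singular points, which gives Theorem \ref{thmA}.

For Theorem \ref{thmB}, Artin vanishing on $\MB(a)$ bounds the weights from below, and duality bounds them from above.

\subsection{Structure of the paper}
In \S\ref{sec:prelim} we fix notation and construct the triangulation. In \S\ref{sec:betti} we define $\MB(a)$ and the degeneration. In \S\ref{sec:limits} we study limits of harmonic metrics. Theorem \ref{thmA} is proved in \S\ref{sec:geom}, and Theorem \ref{thmB} and Corollary \ref{corC} in \S\ref{sec:cohom}.

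\section{Preliminaries: harmonic bundles, ultrapowers, and spectral curves}\label{sec:prelim}

\spa Fix $x_0\in C$ and put $\zeta=\ee^{2\pi\sqrt{-1}d/r}$. By a local system on $C$ we mean one on $C\setminus\{x_0\}$ with monodromy $\zeta$ around $x_0$. The variety $\MB$ parametrises the semisimple ones of rank $r$, with trivial determinant if $G=\SL_r$. It is normal, since it is locally modelled on quiver varieties \cite{GoM88,CB03}. We identify $\MB$ and $\MD$ as topological spaces via $\Psi$ \cite{Sim94}, and call this space $M$.

The Hitchin map is projective and $\C^*$-equivariant. Its image $B$ is a cone of dimension $n$, equal to $\Lambda$ if $g\ge2$. Put $\|a\|=\max_i\|a_i\|^{1/i}$, where $a_i\in H^0(C,K_C^i)$ are the components of $a$. Unless $\SL_r$ is mentioned, we take $G=\GL_r$.

\spa We use the following form of the Kempf--Ness theorem \cite{KN79}. If a reductive group acts on an affine variety, then every point $y$ of the quotient has a lift with closed orbit whose norm is bounded by a fixed polynomial in $|y|$.

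\spa A point $\rho\in M$ has a harmonic metric, which minimises the energy \cite{Cor88}. The flat connection is $\nabla+\theta+\theta^*$, where $\nabla$ is unitary and $\theta$ is the Higgs field. The Bochner formula gives
\begin{equation}\label{eq:bochner}
\sup_C|\theta|^2+\int_C\big(|\nabla\theta|^2+|[\theta,\theta^*]|^2\big)=O\big(1+\|\chi(\rho)\|^2\big);
\end{equation}
see \cite{Hit87} and \cite[\S2]{Sim92}. Let $z_1,z_2,\dots$ be finitely many traces which generate $\C[\MB]$, and put $E=\max(2,|z_1|,|z_2|,\dots)$. By Kempf--Ness, $\rho$ is given by matrices of size $E^{O(1)}$. Geodesic interpolation then produces a metric of energy $O((\log E)^2)$. Hence
\begin{equation}\label{eq:height}
\|\chi(\rho)\|=O(\log E(\rho)).
\end{equation}

\spa\label{par:ultra} Fix a non-principal ultrafilter on $\mathbb N$ and real numbers $t_k\to\infty$. Limits are taken along the ultrafilter. Let $\F$ be the ultrapower of $\C$, and put $|c|=\lim|c_k|^{1/t_k}\in[0,\infty]$ for $c=(c_k)\in\F$. Then $\cO=\{|c|\le1\}$ is a valuation ring of the algebraically closed field $\F$, so it is henselian. The quotient $\K=\{|c|<\infty\}/\{|c|=0\}$ is a complete non-Archimedean field.

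\spa Fix $a\in\Lambda$. Its \textbf{sheets} are the roots $\lambda_1,\dots,\lambda_r$ of the characteristic polynomial. They are multivalued holomorphic $1$-forms, listed with multiplicity. Equal sheets form a \textbf{block}. The \textbf{branch points} are the finitely many points of $C$ where two distinct sheets meet. Let $\phi_i$ be a local primitive of $-2\operatorname{Re}\lambda_i$, the same for all sheets in a block. From now on, a \textbf{root} is a non-constant difference $\phi_j-\phi_i$. Roots are harmonic.

A smooth embedded arc is \textbf{noncritical} if it avoids the branch points and the derivative of every root along it is nowhere zero. We allow an endpoint to be a branch point, and impose no condition there.

A small disc $D$ is a \textbf{lens} if it lies in a larger disc without branch points, which contains two points $p,q$ such that each point of $D$ lies on a noncritical arc from $p$ to $q$ in the larger disc. By perturbing a short noncritical arc, we see that every point other than a branch point is interior to a lens.

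\begin{lemma}\label{lem:sectors}
Let $x\in C$, and normalise $\phi_i(x)=0$. In a small disc about $x$ the roots vanish along finitely many arcs issuing from $x$, called \textbf{Stokes curves}, and they change sign where they vanish. Each \textbf{sector} between consecutive Stokes curves is swept out by noncritical arcs from $x$, which are transverse to the circles about $x$ and converge to the two Stokes curves. Along a Stokes curve each root is zero or strictly monotone.
\end{lemma}
\begin{proof}
A root is the real part of a Puiseux series of some order $\mu>0$. In polar coordinates $(\varrho,\vartheta)$, on a bounded range of $\vartheta$, it therefore equals
\[\varrho^\mu\cdot(\text{unit})\cdot\prod\nolimits_l(\vartheta-\vartheta_l(\varrho)),\]
where the unit and the $\vartheta_l$ are analytic in a fractional power of $\varrho$, and the $\vartheta_l(0)$ are distinct. For small $\varrho>0$, any two of the curves $\vartheta=\vartheta_l(\varrho)$ coming from the various roots are equal or disjoint.

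Between consecutive curves $\vartheta_\pm$ take the arcs $\vartheta=(1-u)\vartheta_-+u\vartheta_+$, for $0\le u\le1$. On such an arc each factor $\vartheta-\vartheta_l$ is a convex combination of two fixed analytic germs of the same sign. Unless it vanishes identically, it satisfies $\varrho\,\partial_\varrho\log|\vartheta-\vartheta_l|\ge-o(1)$ uniformly in $u$. The same derivative for the root is then at least $\mu-o(1)>0$.
\end{proof}

If there are no roots, we take the radii as the arcs of Lemma \ref{lem:sectors}.

\begin{lemma}\label{lem:triangulation}
There is a triangulation of $C$ with noncritical edges, whose vertices include $x_0$ and the branch points, such that each face either lies in a lens or is a union of initial segments of the arcs of Lemma \ref{lem:sectors} at one of its vertices.
\end{lemma}
\begin{proof}
This is a form of Thurston's jiggling \cite{Thu74}. Remove small discs about $x_0$ and the branch points. Triangulate the rest by geodesic triangles of comparable size, with angles bounded below and mesh tending to $0$. At each point only boundedly many directions are critical for a root. So we can move the vertices one at a time, by a small fixed fraction of the mesh, until every edge makes a definite angle with those directions and no boundary vertex lies on a Stokes curve.

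For small mesh the edges are then noncritical and the faces lie in lenses. Each boundary polygon is $C^1$-close to a circle, so it meets each arc of Lemma \ref{lem:sectors} once. Join its vertices to the centre along these arcs.
\end{proof}

\spa\label{par:corner} Fix such a triangulation. On the boundary of a face a root has exactly one local minimum and one local maximum. By the maximum principle, its minimum on the face is attained at a single vertex, and the subsets of the face where it is positive or negative are connected. It follows that a root vanishing at a vertex $x$ changes sign at most once across a corner at $x$. Indeed, a sign pattern $+,-,+$ would give a loop through $x$ enclosing a component of the negative set, and similarly for $-,+,-$.

\section{The Betti moduli space of a spectral curve}\label{sec:betti}

\subsection{Stokes data}
Let $\mathsf V\subset C$ be a finite set containing $x_0$ and the branch points. Let $\Sigma^\circ$ be the part of the reduced spectral curve over $C\setminus\mathsf V$. On a sector at $x\in\mathsf V$, the blocks are totally ordered by the functions $\phi_i$ normalised at $x$.

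\begin{definition}\label{def:stokes}
A \textbf{Stokes structure} at $x$ is an $r$-dimensional vector space $V_x$ with an increasing flag for each sector. The graded pieces of the flag are indexed by the blocks in their order on that sector, and have the sizes of the blocks as dimensions. We require the flags of any two adjacent sectors to come from one grading of $V_x$ by the blocks. This identifies their graded pieces canonically, so the graded pieces form a local system on $\Sigma^\circ$ over a punctured disc about $x$.

A \textbf{Stokes datum} consists of a local system $\cL$ on $\Sigma^\circ$, a Stokes structure at each $x\in\mathsf V$, and isomorphisms of the graded local systems with $\cL$. At $x_0$ the monodromy of the graded local system is first multiplied by $\zeta$.

The variety $\MB(a)$ is the reduced affine GIT quotient parametrising Stokes data. For $G=\SL_r$ we require the direct image of $\cL$ to have trivial determinant.
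\end{definition}

For example, if $r=2$ and $\lambda=\pm z^{k/2}dz$, then a Stokes structure at $z=0$ is a cyclic sequence of $k+2$ lines in a plane, each different from the next.

The GIT quotient makes sense by the next lemma. It shows that Stokes data, with bases of the $V_x$ and of finitely many fibres of $\cL$, form an affine scheme. The group of changes of bases is reductive.

\begin{lemma}\label{lem:affine}
The scheme of Stokes structures at $x$ on $\C^r$ is affine.
\end{lemma}
\begin{proof}
We may assume that there are at least two blocks. On a Stokes curve, group the blocks into \emph{clusters} on which the $\phi_i$ agree. Crossing the curve reverses the order inside each cluster and preserves the order of the clusters. So two adjacent flags come from one grading if and only if
\begin{enumerate}
\item they induce the same flag indexed by the clusters, and
\item they induce opposite flags on each of its graded pieces.
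\end{enumerate}
The conditions (1) define a closed subscheme $Y$ of a product of flag varieties.

For real weights $w$ on the blocks, let $D_l(w)=\sum_i w_i[\det\mathrm{gr}_i]\in\operatorname{Pic}(Y)_\R$, where the graded pieces are those of the $l$-th sector. If $w$ is strictly ordered like $\phi$ on that sector, this class comes from an ample class on the $l$-th flag variety. Condition (2) is the non-vanishing of determinants, which are sections of the classes $D_{l+1}(1_J)-D_l(1_J)$. Here $J$ runs over the final segments of the clusters, ordered by $\partial_\vartheta\phi_i$. If $J$ is a whole cluster, the class is zero.

Work on a small circle about $x$, and let $\vartheta_l$ be the point between the sectors $l$ and $l+1$. Define $\psi_i$ by $\partial_\vartheta\psi_i=-\phi_i$, integrating the Puiseux series term by term. For a root of order $\mu$ we have
\[\psi_j-\psi_i=\mu^{-2}\partial_\vartheta(\phi_j-\phi_i)+o(\varrho^\mu).\]
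Hence in each cluster $\psi(\vartheta_l)$ is strictly ordered like $\partial_\vartheta\phi(\vartheta_l)$. So the left side of
\[\sum_l\Big(D_{l+1}(\psi(\vartheta_l))-D_l(\psi(\vartheta_l))\Big)=\sum_lD_l\Big(\int_{\vartheta_{l-1}}^{\vartheta_l}\phi\,d\vartheta\Big)\]
is a combination of all the determinantal classes with positive coefficients. The right side is ample. After perturbing the coefficients to rational ones, we see that our scheme is the non-vanishing locus of a section of an ample line bundle on $Y$.
\end{proof}

\begin{lemma}\label{lem:grading}
Suppose that no root changes sign twice along a run of consecutive sectors. Then their flags come from one grading. Such gradings form a torsor under the unipotent group of the roots which are positive on all these sectors.
\end{lemma}
\begin{proof}
We use induction on the length of the run. The gradings which split the $l$-th flag form a torsor under a unipotent group $U$. Those which also split the earlier flags form an orbit of a subgroup $U'$, and those which also split the next flag form an orbit of a subgroup $U''$. By hypothesis $\Lie U=\Lie U'+\Lie U''$. Orbits of unipotent groups on affine varieties are closed, so $U=U'U''$, and the two orbits meet.
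\end{proof}

At a point which is not a branch point, Lemma \ref{lem:grading} applies to two complementary half circles. It shows that a Stokes structure there is just a graded vector space. Hence $\MB(a)$ does not depend on $\mathsf V$. We take $\mathsf V$ to be the set of vertices of the triangulation.

\subsection{A degeneration to $\MB(a)$}
\spa\label{par:family} Let $\Gamma\subset\R$ be the group generated by the increments of the $\phi_i$ along the edges. Choose a basis $\gamma_1,\dots,\gamma_m>0$ of $\Gamma$ such that every positive increment of a root along an edge is an $\mathbb N$-linear combination of the $\gamma_j$. Such a basis exists by the Perron algorithm. Put
\[R=\C[T^{\gamma_1},\dots,T^{\gamma_m}]\subset\C[\Gamma],\qquad\A^m=\Spec R.\]
We regard the ring $\cO$ of \eqref{par:ultra} as an $R$-algebra by any choice of images with $|T^{\gamma_j}|=\ee^{-\gamma_j}$.

Number the sheets over each face. For a vertex, edge or face $P$, let $\fa(P)$ be the ring of tuples $(h_x)$ of $r\times r$ matrices over $R$, indexed by the vertices of $P$, such that
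\begin{equation}\label{eq:order}
h_{y,ij}=T^\gamma h_{x,ij}\quad\text{whenever $\phi_j-\phi_i$ increases by $\gamma\ge0$ from $x$ to $y$.}
\end{equation}
The $(i,j)$-entries are freely determined by the one at the vertex where $\phi_j-\phi_i$ is minimal. So $\fa(P)$ is a free direct summand of $\prod_x\fa(x)$. For an edge, we index rows and columns by the sheets over the two adjacent faces, matched across the edge.

Let $\cZ\to\A^m$ be the affine scheme of tuples $h_e\in\fa(e)^\times$, one for each edge, such that the product of the $h_{e,x}^{\pm1}$ around each vertex $x$ is $1$, or $\zeta$ if $x=x_0$. The smooth group scheme $\cG=\prod_f\fa(f)^\times$ acts on $\cZ$. It contains the constant reductive group $\bL$ of block diagonal matrices.

\spa Over $(\C^*)^m\subset\A^m$, a point of $\cZ$ defines a local system. It has a flat frame $v^{f,x}$ for each corner $(f,x)$, with
\[v_i^{f,y}=T^{\phi_i(y)-\phi_i(x)}v_i^{f,x},\qquad v^{f',x}=v^{f,x}h_{e,x}\quad\text{if }e=f\cap f'.\]
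This gives a $\cG$-invariant morphism $\hol$ from $\cZ|_{(\C^*)^m}$ to $\MB$.

\spa\label{par:special} Over $0\in\A^m$, condition \eqref{eq:order} says that $h_{e,x}$ and $h_{e,y}$ preserve the flags given by the order of the blocks along $e$ at $x$ and at $y$, and have the same block diagonal part. These parts glue to a local system $\cL$ on $\Sigma^\circ$. Thus a point of the special fibre $\cZ_0$ is a Stokes datum, with a frame of $\cL$ over each face and a grading of $V_x$ splitting the flags in each corner $(f,x)$.

Similarly $\cG_0=\bU\rtimes\bL$, where $\bU$ is a product of unipotent groups indexed by the corners. By \eqref{par:corner} and Lemma \ref{lem:grading}, the gradings exist for every Stokes datum and form a torsor under $\bU$.

\begin{proposition}\label{prop:family}
There is an affine scheme $\cX\to\A^m$ with reduced special fibre $\MB(a)$, and a morphism $\hol\colon\cX|_{(\C^*)^m}\to\MB$, with the following properties.
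\begin{enumerate}
\item There is a surjection $q\colon\cZ(\cO)\to\cX(\cO)$ which commutes with $\hol$, is $\cG(\cO)$-invariant, and factors through $(\cZ\git\bL)(\cO)$.
\item The coordinate vector fields of $\A^m$ lift to algebraic vector fields on $\cX$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1. A slice.} By Lemma \ref{lem:affine}, Stokes data with frames of $\cL$ over the faces and bases of the $V_x$ form an affine scheme. The reductive group $\prod_x\GL(V_x)$ acts on it with unipotent stabilisers. Closed orbits have reductive stabilisers, so they are free. Since every orbit closure contains a closed orbit, all orbits are free. The quotient $\mathscr Y$ is affine, and by \eqref{par:special} the map $\cZ_0\to\mathscr Y$ is a $\bU$-torsor.

This torsor is $\bL$-equivariantly trivial, because $\bU$ is an iterated extension of $\bL$-modules, $\mathscr Y$ is affine and $\bL$ is reductive. We obtain an equivariant map $s\colon\cZ_0\to\bU\cong\Lie\bU$ whose zero scheme is a section. Extend $s$ equivariantly to $\cZ$, and put $\cZ'=\{s=0\}$.

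Along $\cZ'_0$ the following two conditions hold:
\begin{itemize}
\item the infinitesimal action followed by $ds$ maps $\Lie\cG/\Lie\bL$ isomorphically to $\Lie\bU$;
\item each $h_e$ has a block Gauss decomposition for the order of the blocks along $e$.
\end{itemize}
Invert an $\bL$-invariant function equal to $1$ on $\cZ'_0$, so that both hold on all of $\cZ'=\Spec A$. Put $\cX=\Spec A^{\bL}$. Its special fibre is $\mathscr Y\git\bL$, and $\hol$ descends to $\cX$.

\emph{Step 2. Proof of (1).} The action map $\widetilde\cZ=\cG\times^{\bL}\cZ'\to\cZ$ is an isomorphism on special fibres. It is \'etale along them, since $\widetilde\cZ$ is locally cut out in $(\cG/\bL)\times\cZ$ by the equations $s(g^{-1}z)=0$, whose Jacobian in $g$ is invertible. It is thus an isomorphism on every infinitesimal neighbourhood of the special fibre. By exactness of invariants, so is $\widetilde\cZ\git\bL\to\cZ\git\bL$.

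Since $\cO$ is henselian, both maps are bijective on $\cO$-points. The projection $\widetilde\cZ\to\cX$ now defines $q$, with the stated invariance and factorisation. It is surjective by Kempf--Ness.

\emph{Step 3. The obstruction module.} Linearise the vertex relations at the universal point of $\cZ'$. We identify the copies of $\fa(x)$ for the various corners at $x$ by conjugation with the $h_{e,x}$. The linearisation is then the map
\[\bigoplus_e\fa(e)\otimes_RA\longrightarrow\bigoplus_x\fa(x)\otimes_RA\]
which sends $\xi\in\fa(e)$, for $e=xy$, to $(\xi_x,-\xi_y)$. Let $N$ be its cokernel. The quotient map to $N$ has the form $(\xi_x)\mapsto\sum_x\tr(\eta_x\xi_x)$, for matrices $\eta_x$ with entries in $N$.

For each edge $e=xy$ and each $\xi\in\fa(e)$ we have $\tr(\eta_x\xi_x)=\tr(\eta_y\xi_y)$. Entry by entry, this says that $(\eta_x,\eta_y)$ itself satisfies \eqref{eq:order}. So on each face $f$ the three matrices $\eta_x$ form an element of $\fa(f)\otimes N$. Together they form an element of $\Lie\cG\otimes N$ which fixes the universal point. By the first condition in Step 1, it lies in $\Lie\bL\otimes N$. In other words, \emph{$\eta_x$ is block diagonal in the frame of every corner at $x$.}

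\emph{Step 4. Proof of (2).} For $e=xy$ write $h_e=u\,l\,u'$. Here $l$ is block diagonal, and $u,u'$ are block unipotent and involve the roots whose minimum on $e$ is at $y$ and at $x$ respectively. The entries of $u_y$, $l$ and $u'_x$ are coordinates on $\fa(e)^\times$ over $\A^m$.

Lift a coordinate vector field $\partial$ of $\A^m$ by keeping these entries fixed. Then
\[(\partial h_{e,x})h_{e,x}^{-1}=(\partial u_x)u_x^{-1},\qquad h_{e,y}^{-1}\partial h_{e,y}=(u'_y)^{-1}\partial u'_y.\]
Each of these matrices is strictly block triangular in the frame of one corner. By Step 3 it has zero trace against $\eta$. So the derivative of the vertex relations along $\partial$ vanishes in $N$, and we can correct the lift to be tangent to $\cZ$ along $\cZ'$.

Correct it further by an element of $\Lie\cG\otimes A$ so that it kills $s$. It is then a derivation of $A$. Its average over $\bL$ restricts to the required derivation of $A^{\bL}$.
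\end{proof}

\begin{remark}\label{rmk:SL}
If $a$ has trace zero, the scalars $\det h_{e,x}=\det h_{e,y}$ define a morphism $\det\colon\cX\to H^1(C,\C^*)$, which extends the determinant of $\hol$. Multiplying the $h_e$ by a scalar cocycle preserves $\cZ$. So in Step 4, before the last two operations, we can correct the lifts so that they kill $\det$. We always do so.
\end{remark}

\section{Non-Archimedean limits of harmonic metrics}\label{sec:limits}

\subsection{Existence of adapted frames}
\spa Let $\rho_k\in M$ satisfy $t_k^{-1}\chi(\rho_k)\to a$, and let $H_k$ be the harmonic metrics. By \eqref{eq:bochner}, parallel transport along a fixed path distorts $H_k$ by at most $\ee^{O(t_k)}$. So the $\rho_k$ define a local system over $\K$, with a Lipschitz family of norms
\[N_x(v)=\lim\|v_k\|_{H_k(x)}^{1/t_k},\qquad x\in C.\]
We compare norms at different points by parallel transport.

Any two of these norms $N,N'$ have a common orthogonal basis $(v_i)$, since this holds for Hermitian norms. Let $\kappa(N,N')$ be the list of the numbers $\log(N'(v_i)/N(v_i))$ in decreasing order. We say that a flat frame $(v_i)$ \textbf{splits} $N$ on a set $P$ if
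\[N_x\Big(\sum c_iv_i\Big)=\max_i|c_i|\,\ee^{\phi_i(x)}\qquad\text{for all }x\in P.\]

\begin{lemma}\label{lem:wkb}
Along a noncritical arc from $p$ to $q$, the list $\kappa(N_p,N_q)$ consists of the numbers $\phi_i(q)-\phi_i(p)$. The same holds along all the arcs of Lemma \ref{lem:sectors}.
\end{lemma}
\begin{proof}
By continuity it suffices to treat noncritical arcs without branch points. Embed such an arc in a thin strip of noncritical arcs, with parameter $s$. By \eqref{eq:bochner} and Fubini, for each $k$ one of these arcs satisfies $\int(|\nabla\theta_k|^2+|[\theta_k,\theta_k^*]|^2)\,ds=O(t_k^2)$.

In a $\nabla$-parallel unitary frame along it, the matrices $t_k^{-1}\theta_k(\partial_s)$ are bounded in $W^{1,2}$. So they converge uniformly. Their limit is normal, with eigenvalues $\lambda_i(\partial_s)$. Flat sections therefore solve $\dot v=t_kA_kv$, where $A_k$ converges uniformly to a Hermitian matrix with eigenvalues $\dot\phi_i$. These eigenvalues have constant multiplicities.

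Let $\alpha(s)$ be the largest one. Let $\Pi(s)$ be a smooth orthogonal projector within $\varepsilon$ of its eigenprojector. For small $\varepsilon$ and large $k$, the spectral gap makes the cone $|v-\Pi v|\le|\Pi v|$ invariant, and on this cone $\partial_s\log|\Pi v|\ge t_k(\alpha-O(\varepsilon))$. Gronwall's inequality gives the matching upper bound. So the logarithm of the norm of the parallel transport is $t_k(\int\alpha\,ds+o(1))$.

Apply the same argument to all exterior powers, and let the width of the strip tend to $0$.
\end{proof}

\begin{lemma}\label{lem:hull}
If a frame splits $N$ at both ends of an arc as in Lemma \ref{lem:wkb}, then it splits $N$ on the whole arc. Consequently $N$ is split on each such arc and on each lens.
\end{lemma}
\begin{proof}
Normalise $\phi_i(p)=0$, and number the sheets so that $\dot\phi_1\ge\dots\ge\dot\phi_r$. Let $x$ be a point of the arc. Put $\alpha=\kappa(N_p,N_x)$ and $\beta=\kappa(N_x,N_q)$, so that $\alpha_i=\phi_i(x)$ and $\alpha_i+\beta_i=\phi_i(q)$.

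Restrict the three norms to the span of $v_j,\dots,v_r$. By Cauchy interlacing, the two new lists are entrywise at least $(\alpha_j,\dots,\alpha_r)$ and $(\beta_j,\dots,\beta_r)$. Taking determinants shows that their total sum is $\sum_{i\ge j}\phi_i(q)$. So equality holds, and $\log N_x(v_j)\le\alpha_j$.

On the other hand $\log N_x(v_1\wedge\dots\wedge v_r)=\sum\alpha_j$. Thus Hadamard's inequality is an equality. This means that the frame is orthogonal for $N_x$, with $\log N_x(v_j)=\phi_j(x)$.

For the last assertion, take a common orthogonal basis of $N_p$ and $N_q$.
\end{proof}

The next lemma is an analogue of Cartan's lemma on holomorphic matrices.

\begin{lemma}\label{lem:glue}
Suppose that $N$ is split on two compact sets $P_1$ and $P_2$ which meet. Assume that every root $\phi$ satisfies
\[\min_{P_1\cap P_2}\phi\in\big\{\min_{P_1}\phi,\ \min_{P_2}\phi\big\},\]
and that a root which is constant on $P_1\cap P_2$ is constant on $P_1$. Then $N$ is split on $P_1\cup P_2$.
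\end{lemma}
\begin{proof}
Let $\mathfrak b,\mathfrak b_1,\mathfrak b_2$ be the rings of matrices over $\K$ with $\log|h_{ij}|\le\phi_j-\phi_i$ on $P_1\cap P_2$, $P_1$, $P_2$ respectively. The two frames differ by some $h\in\mathfrak b^\times$. We must show that $h\in\mathfrak b_1^\times\mathfrak b_2^\times$.

Let $\bar\phi_i$ be the mean of $\phi_i$ for a probability measure with support $P_1\cap P_2$. Use the algebra norm $\|h\|=\max|h_{ij}|\,\ee^{\bar\phi_i-\bar\phi_j}$. The entries for which $\phi_j-\phi_i$ is not constant on $P_1\cap P_2$ contribute less than $1$ to it. So the remaining entries of $h$ form a unit of $\mathfrak b_1$. Dividing by this unit, we may assume that $h=1+y$ with $\|y\|<1$.

By hypothesis we can distribute the entries of $y$ as $y=y_1+y_2$, with $y_l\in\mathfrak b_l$. Then
\[(1+y_1)^{-1}h(1+y_2)^{-1}=1+y',\qquad y'\in\mathfrak b,\quad\|y'\|\le\|y\|^2.\]
Iterate. The products converge because $\K$ is complete.
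\end{proof}

\begin{proposition}\label{prop:exist}
If $t_k^{-1}\chi(\rho_k)\to a$, then the point $(\rho_k)\in\MB(\F)$ lies in $\hol(\cZ(\cO))$.
\end{proposition}
\begin{proof}
We first show that $N$ is split on every face. For a face in a lens this is Lemma \ref{lem:hull}. Otherwise the face is swept out by arcs $oy$, where $o$ is a vertex and $y$ runs along the opposite edge.

Fix $y$, and let $P_1=oy$. Let $P_2$ be the union of a short final segment of $P_1$ and a much smaller disc about $y$, all contained in a lens. A root which increases strictly towards $y$ has the same minimum on $P_1\cap P_2$ as on $P_2$. Any other root has the same minimum on $P_1\cap P_2$ as on $P_1$. By Lemma \ref{lem:glue}, one frame splits $N$ at $o$ and near $y$. By Lemma \ref{lem:hull}, it splits $N$ on all the arcs $oy'$ with $y'$ near $y$.

So we can cut the face along noncritical arcs into finitely many triangles on which $N$ is split. A root is monotone along the opposite edge, and its minimum on each triangle is attained at a vertex. Hence Lemma \ref{lem:glue} lets us glue the triangles one after another.

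Finally, lift the splitting frames of the faces to $\F$. On an edge the two adjacent frames define the same norms. This says that the transition matrix and its inverse lie in $\fa(e)\otimes_R\cO$.
\end{proof}

\subsection{Uniqueness}
\begin{proposition}\label{prop:unique}
Let $z$ and $z'$ be $\cO$-points of the schemes $\cZ$ attached to $a$ and $a'$, with $\hol(z)=\hol(z')$. Then $a=a'$. If moreover the two schemes are the same $R$-scheme, then $q(z)=q(z')$.
\end{proposition}
\begin{proof}
\emph{Step 1. Subharmonicity.} Let $V$ be the local system over $\F$ defined by $z$. Declare that the frames of the faces split a family of norms $N$ on $V$. These norms agree along the edges.

At an interior point of an edge, the entries of $h_e$ outside the blocks satisfy their bounds strictly, since roots are strictly monotone. So the frame of either adjacent face splits $N$ in a whole neighbourhood of that point.

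Now take a non-zero flat tensor in $V$, or in $V$ and the local system $V'$ of $z'$. Rescale it by $\F^*$ to have finite non-zero norm. The logarithm of its norm is continuous, and away from the vertices it is locally a maximum of finitely many harmonic functions. Hence it is subharmonic.

\emph{Step 2. Reduction to semisimple local systems.} Let $W\subset V$ be a local subsystem. The log-norm of a generator of $\det W$ is subharmonic, and it is well defined on $C$ up to additive constants. Its Laplacian has total mass zero, so it is harmonic.

On a face $f$ it equals $\max_I(\log|p_I|+\sum_{i\in I}\phi_i)$, where the $p_I$ are the Pl\"ucker coordinates of $W$. Therefore a single $I$ attains the maximum on all of $f$. So $W$ is a graph over the coordinate subspace $I$, and its matrix, with entries $\pm p_{(I\setminus j)\cup i}/p_I$, lies in $\fa(f)\otimes\cO$.

After acting by $\cG(\cO)$, we may thus assume that $W$ is a coordinate subspace on each face. A cocharacter of $\bL$ then degenerates $z$ to a point of $\cZ(\cO)$ with local system $W\oplus V/W$. By Proposition \ref{prop:family}(1) this does not change $q(z)$. Repeating, we may assume that $V$ and $V'$ are semisimple. Then there is an isomorphism $\psi\colon V\to V'$.

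\emph{Step 3. Diagonalising $\psi$.} By Step 1 and the maximum principle, each $\wedge^l\psi$ has constant norm on $C$ after rescaling. Work on a face if the two sets of data coincide, and on a small disc inside a face of each triangulation otherwise. There the function
\[\log\|\psi\|=\max_{i,j}\big(\log|\psi_{ij}|+\phi'_i-\phi_j\big)\]
is constant. So one term equals the maximum identically, and for this term $\lambda'_i=\lambda_j$.

Clear its row and column by elementary matrices. These preserve the norms, since the chosen entry dominates everywhere. Up to a constant, the remaining matrix has the same norm as $\wedge^2\psi$, so we can continue. In the end $\psi$ is a monomial matrix which matches equal sheets. Hence $a=a'$.

If the data coincide, we have modified $z$ and $z'$ by $\cG(\cO)$ so that they differ by an element of $\bL(\F)$. Proposition \ref{prop:family}(1) gives $q(z)=q(z')$.
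\end{proof}

\begin{remark}\label{rmk:anyfield}
The proof that $a=a'$ uses only the two families of norms and the equality of traces. It applies equally over any algebraically closed non-Archimedean field of characteristic zero.
\end{remark}

\begin{remark}[Relation to other work I]
Ultralimits of representations and of harmonic maps were studied in \cite{Par12,KNPS15}. The principle that noncritical arcs map into apartments comes from \cite{KNPS15}. Lemma \ref{lem:wkb} is a coarse form of Mochizuki's estimate \cite{Moc16}, which here has to hold for varying Higgs bundles and non-reduced limits. For smooth spectral curves, $\hol$ plays the role of the non-abelianisation map of \cite{GMN13}.
\end{remark}

\section{The fibrewise geometric P=W conjecture}\label{sec:geom}

\subsection{Neighbourhoods of Hitchin fibres}\label{sec:proofA}
Consider pairs $(t,\epsilon)\in\R_{>0}\times(\C^*)^m$. We say that a statement holds \textbf{eventually} if it holds whenever $t$ is large enough and each $-t^{-1}\log|\epsilon_j|$ is close enough to $\gamma_j$. We construct maps $\iota_\epsilon$ which eventually have the properties in Theorem \ref{thmA}. The map $\iota_t$ is the one for $\epsilon_j=\ee^{-t\gamma_j}$.

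\begin{proof}[Proof of Theorem \ref{thmA}]
\emph{Step 1. The maps.} The statement does not depend on the embedding of $\MB(a)$, so we may use a closed embedding $\cX\subset\C^N\times\A^m$. The vector fields of Proposition \ref{prop:family}(2) have polynomial coefficients. Integrate them over the segment from $0$ to $\epsilon$.

For small $\delta$, eventually the speed is $o(1)$ on the ball of radius $2\ee^{\delta t}$, because $|\epsilon|$ decays at a fixed exponential rate. So the flow embeds $\MB(a)_{<\ee^{\delta t}}$ holomorphically as an open subset of the reduced fibre $\cX_\epsilon$, and moves points by $o(1)$. Running the flow backwards shows that the image contains all the points of norm at most $\ee^{\delta t}-1$. Let $\iota_\epsilon$ be this embedding followed by $\hol$.

\emph{Step 2. The inclusions.} Take pairs $(t_k,\epsilon_k)$ with $t_k\to\infty$ and $-t_k^{-1}\log|\epsilon_{k,j}|\to\gamma_j$. Then $\cX(\cO)$ consists of the sequences $x_k\in\cX_{\epsilon_k}$ of norm at most $\ee^{o(t_k)}$.

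By Propositions \ref{prop:family}(1) and \ref{prop:unique}, $\hol$ is injective on $\cX(\cO)$. By Proposition \ref{prop:exist}, its image contains every $(\rho_k)$ with $t_k^{-1}\chi(\rho_k)\to a$. Conversely, let $(\rho_k)$ lie in the image. By \eqref{eq:height} the sequence $t_k^{-1}\chi(\rho_k)$ has a limit $a'$. Propositions \ref{prop:exist} and \ref{prop:unique} give $a'=a$.

These three facts imply, in order, that $\iota_\epsilon$ is eventually injective on a closed ball of radius $\ee^{\delta_1t}$ for some $\delta_1>0$, that (2) holds, and that (1) holds. In each case, counterexamples with $\delta\to0$, or with $U$ shrinking to $a$, would form a sequence contradicting the corresponding fact.

By (2), the image of that closed ball contains an open set $\chi^{-1}(tU)$. By (1), this open set contains the image of $\MB(a)_{<\ee^{\delta_0t}}$ for some $\delta_0>0$. So on the latter ball $\iota_\epsilon$ is a homeomorphism onto an open subset of $\MB$. It is biholomorphic because $\MB$ is normal.

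\emph{Step 3. The group $\SL_r$.} By Remark \ref{rmk:SL}, $\iota_\epsilon$ commutes with the determinant. Restricting to trivial determinant gives the same statements for $\SL_r$.

\emph{Step 4. Homotopy type.} By semialgebraic triviality, $a$ has arbitrarily small neighbourhoods $U$ for which $\MD(a)\subset\chi^{-1}(U)$ is a homotopy equivalence and induces an isomorphism on cohomology with coefficients in $\IC$. The same holds for $\MB(a)_{<R}\subset\MB(a)$ when $R$ is large. By (1) and (2) there is eventually a chain
\[\iota_\epsilon\big(\MB(a)_{<\ee^{\delta't}}\big)\subset\chi^{-1}(tU')\subset\iota_\epsilon\big(\MB(a)_{<\ee^{\delta t}}\big)\subset\chi^{-1}(tU).\]
Each composite of two consecutive inclusions is a homotopy equivalence and an isomorphism on $IH^*$. Hence so is each inclusion.
\end{proof}

\subsection{Hitchin directions and boundary divisors}
From now on $G$ is either group. Let $S=(B\setminus0)/\R_{>0}$, and let $\bar\chi\colon M\setminus\chi^{-1}(0)\to S$ be the projection. Let $Z$ be a closed subset of the boundary of a projective compactification of $\MB$. Its \textbf{cluster set} is the compact set of limits of $\bar\chi(\rho_k)$, for sequences $\rho_k$ converging to a point of $Z$.

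The next result is a variant of the continuity theorem of Huang and Su \cite[Theorem B(1)]{HS26a}. We deduce it from \S\ref{sec:limits}.

\begin{proposition}\label{prop:small}
For every $\varepsilon>0$ there is a projective compactification of $\MB$ whose irreducible boundary components all have cluster sets of diameter at most $\varepsilon$.
\end{proposition}
\begin{proof}
Let $\mathcal A$ be the countable ring generated by the trace functions. For $\rho_k\to\infty$ put $t_k=\log E(\rho_k)$. We obtain a seminorm $\nu(f)=\lim|f(\rho_k)|^{1/t_k}$ on $\mathcal A$ and, by \eqref{eq:height}, a limit $a=\lim t_k^{-1}\chi(\rho_k)$. Here $a\ne0$, since otherwise Proposition \ref{prop:exist} would give $\nu(z_i)\le1$ for all $i$.

The point $a$ depends only on $\nu$. Indeed, for two sequences with the same $\nu$, the two fields $\K$ embed in one algebraically closed valued field over $\mathcal A/\ker\nu$. There the two local systems have the same traces, and Proposition \ref{prop:exist} and Remark \ref{rmk:anyfield} apply.

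By a diagonal argument, each such $\nu$ therefore admits a finite system of inequalities $|f|<E^b$ or $|f|>E^b$, with $f\in\mathcal A$ and $b\in\Q$, such that:
\begin{itemize}
\item $\nu$ satisfies the corresponding strict inequalities;
\item outside a compact set, $\bar\chi$ varies by at most $\varepsilon$ on the points satisfying the system.
\end{itemize}
The seminorms $\nu$ form a compact set, so finitely many systems suffice.

Each inequality can be written as $|F_1|<|F_2|$, for tuples of regular functions with no common zero and the maximum norm. Choose a compactification to which all the maps $[F_1:F_2]$ extend. To each system attach the Zariski closed subset of the boundary where all its $F_1$-coordinates vanish. These sets cover the boundary, because $|F_1|/|F_2|\to0$ along a sequence whose seminorm satisfies the strict inequality. Each system holds near its own set, and each boundary component lies in one of the sets.
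\end{proof}

\begin{remark}
Take a dlt compactification which dominates the one in Proposition \ref{prop:small}. Send each vertex of its dual complex $\mathcal D$ to a point of the corresponding cluster set. For small $\varepsilon$ this extends to a map $\mathcal D\to S$, whose composite with the evaluation map of \cite[\S4.2]{MMS22} is homotopic to $\bar\chi$. This is the square of the original conjecture. For $d=0$ a Hitchin section gives a right homotopy inverse. So $\mathcal D\to S$ is a homotopy equivalence once $\mathcal D$ is known to be a sphere, which is \cite[Theorems D and E]{MMS22} for $g=1$ and \cite[Theorem 1.2]{HS26b} for $g\ge2$.
\end{remark}

\section{Cohomological vs geometric P=W in all weights}\label{sec:cohom}

\subsection{Mixed Hodge structures at infinity}
\spa\label{par:perverse} Normalise $\IC$ to be $\Q$ on the smooth locus of $M$. It depends only on the topology of $M$. Put $K=R\chi_*\IC$. By the decomposition theorem \cite{BBD82},
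\[K\cong\bigoplus\nolimits_k\cP_k[-k],\]
where each $\cP_k[n]$ is a semisimple perverse sheaf on $B$. The \textbf{perverse filtration} $P_k$ on the cohomology of $K$ over any subset is the part coming from the $\cP_l$ with $l\le k$.

Fix a $\C^*$-invariant Whitney stratification of $B$ for which $K$ is constructible, and along whose strata the reduced spectral curves have a simultaneous normalisation and constant multiplicities. Both $K$ and the stratification descend to $S$, which has real dimension $2n-1$.

\spa\label{par:mhs} Let $A\subset S$ be compact. Let $j$ be the inclusion of $\MB$ in a projective compactification, and let $Z$ be a Zariski closed subset of the boundary. We say that $Z$ \textbf{surrounds} $A$ if $A$ has a neighbourhood $U$ such that the closure of $\bar\chi^{-1}(U)$ meets the boundary only inside $Z$. This property is preserved by passing to a larger compactification and by intersections, so these sets $Z$ form a directed system.

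In the compactification of Proposition \ref{prop:small}, the union of the components whose cluster sets meet $A$ surrounds $A$. Its own cluster set lies within $\varepsilon$ of $A$. Hence the deleted neighbourhoods of the sets surrounding $A$ and the sets $\bar\chi^{-1}(U)\cap\{\|\chi\|>R\}$ are cofinal in each other. Therefore
\[H^*(A,K)=\varinjlim_ZH^*(Z,Rj_*\IC).\]
By Saito's theory \cite{Sai90,DS90}, the right side is a direct limit of mixed Hodge structures. The same construction applies to compact pairs $A'\subset A$. Restriction maps, connecting maps and the map $IH^*(\MB)\to H^*(S,K)$ are morphisms for these structures.

It also applies to the complex $\omega=\mathbb D_{\MB}[-4n](-2n)$ in place of $\IC$. The cup products induced by $\IC\otimes\IC\to\omega$ are morphisms, and so is the trace
\[H^{4n-1}(S,R\chi_*\omega)\to H^{4n}_c(\MB,\omega)=\Q(-2n).\]

\begin{lemma}\label{lem:compare}
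Let $a\in B\setminus0$ have image $\beta\in S$. Then $\Psi_a^*\colon IH^*(\MB(a))\to H^*(\{\beta\},K)$ is an isomorphism of mixed Hodge structures.
\end{lemma}
\begin{proof}
Choose $Z$ surrounding $\beta$ such that $H^*(Z,Rj_*\IC)$ surjects onto $H^*(\{\beta\},K)$. Restrict $\cX$ to a curve $\epsilon_j=s^{b_j}$, where $b\in\mathbb N^m$ has direction close to $(\gamma_j)$. For $\SL_r$, restrict also to trivial determinant. Call the reduced family $\cX^1\to\A^1$. It is analytically locally trivial along its special fibre $\MB(a)$.

By the proof of Theorem \ref{thmA}, after shrinking $\cX^1$ around $\MB(a)$ the morphism $\hol$ is smooth, so it pulls $\IC$ back to $\IC$. By property (1), the image of a sequence converging to a point of $\MB(a)$ accumulates only on $Z$. So the special fibre of the closure of the graph of $\hol$ maps to $Z$.

Pullback, proper base change and the canonical map to the nearby cycles $\psi_s$ give morphisms of mixed Hodge structures
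\[H^*(Z,Rj_*\IC)\to H^*\big(\MB(a),Rj_*\IC_{\cX^1\setminus\MB(a)}\big)\to H^*(\MB(a),\psi_s\IC)=IH^*(\MB(a)).\]
The last equality holds by local triviality. Topologically the composite is pullback by $\iota_\epsilon$ on a large ball, which does not change when $\epsilon$ is deformed to $(\ee^{-t\gamma_j})$. So it is the surjection onto $H^*(\{\beta\},K)$ followed by $(\Psi_a^*)^{-1}$.
\end{proof}

\subsection{Weights and perversity}\label{sec:proofB}
Let $a\ne0$ lie in a stratum of complex codimension $c$. Let $V_a^*$ be the stalk at $a$ of the summands of $K$ whose support is the closure of that stratum. The part $V_a^q$ of degree $q$ comes from $\cP_{q-c}$.

\begin{lemma}\label{lem:pure}
$V_a^q$ is a Hodge substructure of the stalk, pure of weight $2(q-c)$.
\end{lemma}
\begin{proof}
\emph{Step 1. A torus action.} Let $\widetilde\Sigma$ be the normalisation of the reduced spectral curve. Contract the symplectic form of $T^*C$ with a tangent vector of the stratum. This gives a holomorphic $1$-form on $\widetilde\Sigma$, which is locally the variation of the sheets and so determines the vector. Hence $n-c\le h^0(K_{\widetilde\Sigma})$. For $\SL_r$ the form has trace zero, counting multiplicities, and $n-c\le h^0(K_{\widetilde\Sigma})-g$.

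Rank one local systems on $\widetilde\Sigma$, trivialised at the points over $\mathsf V$, form a torus. It acts on Stokes data by tensoring $\cL$. By the inequalities above, it contains a subtorus $\mathbb T$ of dimension $2(n-c)$ which maps with finite kernel to $H^1(\widetilde\Sigma,\C^*)$, and which preserves the determinant in the case of $\SL_r$.

\emph{Step 2. The lower bound.} The monodromies of $\det\cL$ are invertible functions on $\MB(a)$. They are semi-invariant under $\mathbb T$, and their characters generate a subgroup of finite index. So $\MB(a)$ is a finite quotient of $\mathbb T\times Y$, where $Y$ is affine of dimension $2c$.

The group $IH^i(Y)$ has weights at least $i$, and it vanishes for $i>2c$ by Artin vanishing. The group $H^l(\mathbb T)$ has weight $2l$. By the K\"unneth formula and Lemma \ref{lem:compare},
\begin{equation}\label{eq:lower}
\mathcal H^q(K)_a\ \text{ has weights at least }2q-2c.
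\end{equation}

\emph{Step 3. The upper bound.} Choose a compact neighbourhood $A=D\times\operatorname{Cone}(L)$ of the image of $a$ in $S$. Here $D$ is a cube of dimension $2(n-c)-1$ in the stratum, and $L$ is the link. The map from costalk to stalk along the stratum vanishes on the summands with larger support. Therefore
\[V_a^q=\operatorname{Im}\big(H^q(A,D\times L;K)\to H^q(A,K)=\mathcal H^q(K)_a\big).\]

The suspension isomorphism $H^q(A,D\times L;K)\cong H^{q+\dim D}(A,\partial A;K)$ is built from restriction and connecting maps, so it respects mixed Hodge structures. By Verdier duality, cup product and trace pair the latter group perfectly with $H^{2n+2c-q}(A,K)$, with values in $\Q(-2n)$. By \eqref{eq:lower}, the weights of $H^q(A,D\times L;K)$ are thus at most
\[4n-\big(2(2n+2c-q)-2c\big)=2q-2c.\]
Together with \eqref{eq:lower}, this proves the lemma.
\end{proof}

\spa Triangulate $S$ compatibly with the strata. An \textbf{open polyhedron} is an open set $U\subset S$ which is a union of open simplices. Let $U^\flat$ be the subcomplex of the barycentric subdivision spanned by the barycentres lying in $U$. Then $H^*(U,K)=H^*(U^\flat,K)$, so this group carries a mixed Hodge structure. Since $U\mapsto U^\flat$ commutes with unions and intersections, Mayer--Vietoris sequences are sequences of mixed Hodge structures.

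\begin{lemma}\label{lem:sub}
For an open polyhedron $U$, each $P_kH^q(U,K)$ is a mixed Hodge substructure.
\end{lemma}
\begin{proof}
We describe it as the kernel of a restriction map, in the spirit of \cite{dCM10}, using the basic sets of \cite{GM80}. Let $A$ be a closed regular neighbourhood of $U^\flat$ in $U$, whose boundary has a collar compatible with the strata. Then $H^*(U,K)=H^*(A,K)$.

Let $\cP$ be the restriction of some $\cP_l$ to $A$, and put $\cP^\vee=\mathbb D_A\cP[1-2n]$. Because of the collar, $\cP^\vee$ is the extension by zero of the dual of $\cP_l$ from the interior of $A$. So for both complexes, the sheaf $\mathcal H^c$ is supported in real codimension at least $2c$.

Triangulate $A$ compatibly with the strata and the boundary. For $J\subset\{0,\dots,2n-1\}$, let $Q_J$ be the subcomplex of the barycentric subdivision spanned by the barycentres of the simplices whose codimension lies in $J$. Call $J$ \emph{good} if
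\[|J\cap[2c,2n-1]|\le\max(0,|J|-c)\qquad\text{for all }c\ge0.\]
For good $J$, the support of $\mathcal H^c$ in $Q_J$ is empty or has dimension less than $|J|-c$. Hence both complexes have no cohomology on $Q_J$ in degrees at least $|J|$.

The sets $\{0,2,\dots,2l-2\}$ with $0\le l\le n$ are good, and so are their complements. Thus for each $0\le p\le2n$ there is a good $J$ of size $p$ with good complement $J'$. The space $A\setminus Q_J$ retracts onto $Q_{J'}$, so $H^i(A,Q_J;\cP)$ is dual to $H^{2n-1-i}(Q_{J'},\cP^\vee)$. It therefore vanishes for $i<p$.

So $H^i(A,\cP)\to H^i(Q_J,\cP)$ is injective for $i<p$ and zero for $i\ge p$. We conclude that
\[P_{q-p}H^q(A,K)=\ker\big(H^q(A,K)\to H^q(Q_J,K)\big).\qedhere\]
\end{proof}

\begin{theorem}\label{thm:local}
For every open polyhedron $U\subset S$, the space $\Gr^P_kH^*(U,K)$ is pure of weight $2k$. Equivalently, $P_k=W_{2k}=W_{2k+1}$ on $H^*(U,K)$.
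\end{theorem}
\begin{proof}
By Lemma \ref{lem:sub}, the groups $\Gr_k^PH^*(U,K)=H^*(U,\cP_k[-k])$ are mixed Hodge structures. They fit into exact Mayer--Vietoris sequences of mixed Hodge structures. We use induction on the number of simplices in $U$.

If $U$ is not the open star of a simplex, then it is the union of two smaller open polyhedra, and Mayer--Vietoris applies.

Suppose that $U$ is the open star of a simplex $\sigma$, and let $a$ lie over the barycentre of $\sigma$. Then $H^*(U,K)$ is the stalk at $a$. Let $U'\subset U$ be the complement of the stratum containing $\sigma$. It is a smaller open polyhedron. Summand by summand we obtain an exact sequence
\[0\to V_a^{k+c}\to\Gr_k^PH^*(U,K)\to\Gr_k^PH^*(U',K).\]
The outer terms have weight $2k$, by Lemma \ref{lem:pure} and by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
If $a\notin B$, both sides vanish by Theorem \ref{thmA}. If $a\in B\setminus0$, apply Theorem \ref{thm:local} to an open star and use Lemma \ref{lem:compare}.

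If $a=0$, the stalk is $IH^*(M)$. The map $IH^*(M)\to H^*(S,K)$ is strict for both filtrations, and they agree on the target by Theorem \ref{thm:local}. Its kernel is the image of $IH^*_c(M)$. Since $\MB$ is affine, the kernel lies in degree $2n$ and is pure of weight $2n$. It is also the summand of $K$ supported at $0$, so it has perversity $n$.

Finally, $IH^{2n}(M)$ has weights at least $2n$. It has perversity at least $n$, because the stalks of the $\cP_k$ vanish above degree $n$. So in degree $2n$ both filtrations vanish for $k<n$, and for $k\ge n$ they are the preimages of the filtrations on $H^{2n}(S,K)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
By Theorem \ref{thmA}, the variety $\MB(a)$ is smooth and $\Psi_a^*$ is a ring isomorphism. The weight filtration and Deligne's splitting of it are compatible with cup product \cite{Del71}. Now apply Theorem \ref{thmB}.
\end{proof}

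\begin{remark}[Relation to other work II]
Definition \ref{def:stokes} is modelled on Stokes filtrations and on the microlocal sheaves of \cite{STZ17,BK16}. The expectation that such moduli spaces are Betti counterparts of compactified Jacobians, with P=W, appears in \cite{STZ17,DMS24}. Dancso, McBreen and Shende \cite{DMS24} prove this for the spaces attached to graphs, which model nodal spectral curves.

Step 2 of Lemma \ref{lem:pure} is a Betti analogue of the freeness argument in Ng\^o's support theorem \cite{Ngo10}. For integral locally planar curves, multiplicativity of the perverse filtration is due to Maulik, Shen and Yin \cite{MSY25}, and multiplicative splittings are studied in \cite{BMSY}. In coprime degree, Corollary \ref{corC} also covers reducible and non-reduced spectral curves.
\end{remark}

\begin{thebibliography}{dCHM12}
\small
\bibitem[BBD82]{BBD82} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
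\bibitem[BK16]{BK16} R. Bezrukavnikov, M. Kapranov, \emph{Microlocal sheaves and quiver varieties}, Ann. Fac. Sci. Toulouse Math. 25 (2016).
\bibitem[BMSY]{BMSY} Y. Bae, D. Maulik, J. Shen, Q. Yin, \emph{On generalized Beauville decompositions}, preprint (2024).
\bibitem[CB03]{CB03} W. Crawley-Boevey, \emph{Normality of Marsden--Weinstein reductions for representations of quivers}, Math. Ann. 325 (2003).
\bibitem[Cor88]{Cor88} K. Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988).
\bibitem[dCHM12]{dCHM12} M. de Cataldo, T. Hausel, L. Migliorini, \emph{Topology of Hitchin systems and Hodge theory of character varieties: the case $A_1$}, Ann. of Math. 175 (2012).
\bibitem[dCM10]{dCM10} M. de Cataldo, L. Migliorini, \emph{The perverse filtration and the Lefschetz hyperplane theorem}, Ann. of Math. 171 (2010).
\bibitem[Del71]{Del71} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).
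\bibitem[DMS24]{DMS24} Z. Dancso, M. McBreen, V. Shende, \emph{Deletion-contraction triangles for Hausel--Proudfoot varieties}, J. Eur. Math. Soc. 26 (2024).
\bibitem[DS90]{DS90} A. Durfee, M. Saito, \emph{Mixed Hodge structures on the intersection cohomology of links}, Compositio Math. 76 (1990).
\bibitem[GM80]{GM80} M. Goresky, R. MacPherson, \emph{Intersection homology theory}, Topology 19 (1980).
\bibitem[GMN13]{GMN13} D. Gaiotto, G. Moore, A. Neitzke, \emph{Spectral networks}, Ann. Henri Poincar\'e 14 (2013).
\bibitem[GoM88]{GoM88} W. Goldman, J. Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES 67 (1988).
\bibitem[Hit87]{Hit87} N. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987).
\bibitem[HMMS]{HMMS} T. Hausel, A. Mellit, A. Minets, O. Schiffmann, \emph{$P=W$ via $\mathcal H_2$}, arXiv:2209.05429.
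\bibitem[HS26a]{HS26a} P. Huang, T. Su, \emph{The geometric P=W conjecture for reductive groups}, arXiv:2612.20976.
\bibitem[HS26b]{HS26b} P. Huang, T. Su, \emph{Trace coordinates at infinity and the geometric P=W conjecture}, arXiv:2612.26816.
\bibitem[KN79]{KN79} G. Kempf, L. Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. 732 (1979).
\bibitem[KNPS15]{KNPS15} L. Katzarkov, A. Noll, P. Pandit, C. Simpson, \emph{Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. 336 (2015).
\bibitem[MMS22]{MMS22} M. Mauri, E. Mazzon, M. Stevenson, \emph{On the geometric P=W conjecture}, Selecta Math. 28 (2022); arXiv:1810.11837.
\bibitem[Moc16]{Moc16} T. Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. 9 (2016).
\bibitem[MS24]{MS24} D. Maulik, J. Shen, \emph{The $P=W$ conjecture for $\GL_n$}, Ann. of Math. 200 (2024).
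\bibitem[MSY25]{MSY25} D. Maulik, J. Shen, Q. Yin, \emph{Perverse filtrations and Fourier transforms}, Acta Math. 234 (2025).
\bibitem[Ng\^o10]{Ngo10} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
\bibitem[Par12]{Par12} A. Parreau, \emph{Compactification d'espaces de repr\'esentations de groupes de type fini}, Math. Z. 272 (2012).
\bibitem[Sai90]{Sai90} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).
\bibitem[Sim92]{Sim92} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).
\bibitem[Sim94]{Sim94} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES 80 (1994).
\bibitem[STZ17]{STZ17} V. Shende, D. Treumann, E. Zaslow, \emph{Legendrian knots and constructible sheaves}, Invent. Math. 207 (2017).
\bibitem[Su26]{Su26} T. Su, \emph{The P=W conjecture for reductive groups}, arXiv:2611.39492.
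\bibitem[Thu74]{Thu74} W. Thurston, \emph{The theory of foliations of codimension greater than one}, Comment. Math. Helv. 49 (1974).
\end{thebibliography}
\end{document}
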